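\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}

\title{{\bf Random rational maps in projective spaces: Green currents without algebraic stability}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Green $(1,1)$-current of an ergodic sequence of rational maps of $\Pp^k$, and of a single meromorphic self-map of a compact K\"ahler manifold, when the dynamical degrees satisfy $\lambda_1^2>\lambda_2$. No algebraic stability is required. Without this gap we obtain convergence in mean for rational maps whose degrees grow like $\lambda_1^n$. In higher bidegree we show that the Green current may fail to exist.
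\end{abstract}

Keywords: complex dynamics, currents, dynamical degrees.

Classification: 32U40, 32H50, 37F80.

\section*{Introduction}

Let $f$ be a holomorphic endomorphism of $\Pp^k$ of degree $d\geq2$ and let $\omega$ be the Fubini--Study form. The forms $d^{-n}(f^n)^*\omega$ converge to the Green current (see \cite{FS}), on which the ergodic theory of $f$ is built. This convergence has been extended in two directions.

The first replaces $f^n$ by a composition of different maps (see \cite{FW}, \cite{DS2}, and \cite{CD} for surface automorphisms). In \cite{DT}, H. de Th\'elin treats ergodic sequences of endomorphisms. They may approach the non-holomorphic maps, provided that the logarithm of the distance to these maps is integrable.

The second allows indeterminacy points. N. Sibony \cite{Si} proved the convergence for \emph{algebraically stable} rational maps, those with $\deg f^n=(\deg f)^n$. Most later constructions use stability on some birational model (see \cite{DF}, \cite{FJ}, \cite{DDG}, \cite{Ba}). Such a model need not exist (see \cite{Fa2}, \cite{BDJ}). Without it, the Green current was obtained for special classes: quasi-stable maps \cite{Ng}, and certain toric surface maps \cite{DR}. A. Russakovskii and B. Shiffman \cite{RS} showed that pull-backs of generic hyperplanes behave like those of $\omega$, so what is missing is the existence of the limit. A. Nerri\`ere \cite{Ne}, who studies random products of plane birational maps, records this problem as open beyond the stable case.

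We solve it here, in every dimension $k\geq2$, under the usual gap condition on the dynamical degrees. We begin with random sequences.

The $(k+1)$-tuples $P$ of homogeneous polynomials of degree $d$, up to a scalar, form a projective space $\Pp^N$. Common factors are allowed, so every rational map of degree at most $d$ is represented. Let $\mathcal M\subset\Pp^N$ be the complement of the endomorphisms of degree $d$, and let $\mathcal D=\{\Jac P\equiv0\}\subset\mathcal M$ be the set of non-dominant maps. For a dominant map $g$ put
$$\deg_qg=\int g^*\omega^q\wedge\omega^{k-q},\qquad \deg g=\deg_1g .$$

Consider an ergodic stationary sequence $(f_n)_{n\geq0}$ in $\Pp^N\setminus\mathcal D$, and let $\Lambda$ be the law of $f_0$. The orbits of an ergodic transformation of $\Pp^N$, used in \cite{DT}, are an example, and so are independent maps. Put $F_n=f_{n-1}\circ\dots\circ f_0$. By Kingman's theorem, the \emph{dynamical degrees} $\lambda_q=\lim(\deg_qF_n)^{1/n}$ exist almost surely and are constant. The measure $\Lambda$ may now be carried by $\mathcal M$.

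\begin{theorem}\label{random}
Assume that $\lambda_1^2>\lambda_2$ and that
$$\int\log^+|\log\dist(f,\mathcal D)|\,d\Lambda(f)<\infty .$$
Then there is a random positive closed $(1,1)$-current $T$ of mass one such that $F_n^*\omega/\deg F_n$ converges to $T$ in probability, and almost surely along a set of integers of density one. Along this set, $F_n^*[H]/\deg F_n$ also converges to $T$ for almost every hyperplane $H$.
\end{theorem}

This complements \cite{DT}, where the degrees are multiplicative and $\lambda_2=\lambda_1^2$. We will see that $T$ is equivariant, and that almost sure convergence along all integers can fail, even for independent maps. For plane birational maps we have $\lambda_2=1$, so the gap only means that the degrees grow exponentially. By \cite{MT}, the theorem therefore applies to every finitely supported random walk on the Cremona group whose support generates a non-elementary semigroup.

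For a single map the convergence holds along all integers, on any compact K\"ahler manifold.

\begin{theorem}\label{single}
Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold $(X,\omega)$, with $\lambda_1^2>\lambda_2$. Then $\lambda_1^{-n}(f^n)^*\omega$ converges to a non-zero positive closed current $T$. We have $f^*T=\lambda_1T$ on the open set where $f$ is a local biholomorphism.

Moreover, there is a linear form $\ell$ on $H^{1,1}(X,\mathbb R)$ such that
$$\lambda_1^{-n}(f^n)^*S\longrightarrow\ell(\{S\})\,T$$
whenever $S$ is a smooth closed real $(1,1)$-form, or a positive closed $(1,1)$-current with zero Lelong numbers.
\end{theorem}

The inequality $\lambda_1^2\geq\lambda_2$ always holds. When it is an equality, the pull-backs may rotate instead of converging, as they do for the monomial map $(x,y)\mapsto(x^2/y,xy^2)$. We can then average.

\begin{theorem}\label{mean}
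Let $f$ be a dominant rational self-map of a projective manifold, and let $\omega$ be a K\"ahler form in an integral class. Assume that $\lambda_1>1$ and $\deg f^n=O(\lambda_1^n)$. Then $\frac1m\sum_{n<m}\lambda_1^{-n}(f^n)^*\omega$ converges to a non-zero positive closed current $T$, with the same invariance property.
\end{theorem}

In bidegree $(p,p)$ the corresponding gap is $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$. It is not sufficient, even together with stability.

\begin{theorem}\label{higher}
There is a rational map $g$ of $\Pp^5$, with dynamical degrees $1,2,4,8,4,2$ and with $\deg_qg^n=2^{qn}$ for all $q\leq3$ and all $n$, such that neither the sequence $8^{-n}(g^n)^*\omega^3$ nor its Ces\`aro means converge.
\end{theorem}

We do not treat the maps for which $\lambda_1^{-n}\deg f^n$ is unbounded, nor bidegree $(2,2)$, and we obtain no speed of convergence.

In Sibony's proof, stability makes the potentials decrease. Our main point is that they still \emph{almost} decrease without it, once suitably normalized. The classes of the normalized pull-backs form a Cauchy sequence for the pseudo-effective order. Hence a fixed term dominates all later ones, up to a small class and an additive constant. We have no control on this constant, but it becomes negligible after pulling back by a long composition. The use of classes on all birational models comes from \cite{BFJ1} and \cite{DaF}, whose estimate $\deg f^n\sim C\lambda_1^n$ we recover on the way. Siu's inequality is used to compare iterates in \cite{Xi}. The argument for zero Lelong numbers adapts that of \cite{Gu}.

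The article is organized as follows. The first section gives the estimates on classes and potentials. The second constructs the random Green current. The third proves the convergence theorems for a single map, and the last is devoted to higher bidegree.

\section{Classes and potentials}

In this section $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $k\geq2$, normalized by $\int\omega^k=1$. Integrals and $L^1$ norms of functions refer to $\omega^k$. All maps are dominant meromorphic self-maps of $X$.

\subsection{Classes}

A \emph{model} is a compact K\"ahler manifold $X'$ with a bimeromorphic holomorphic map $\pi:X'\to X$. By Hironaka's theorem, two models are dominated by a third. A \emph{model current} $S$ is a difference of positive closed $(1,1)$-currents on a model. We identify it with its pull-backs to higher models, defined by local potentials. It is a \emph{model form} if it is smooth on some model. Its \emph{trace} is the current $S_X=\pi_*S$.

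If $S$ lives on $X'$, we define $g^*S$ on a model where $g$ lifts to a holomorphic map to $X'$. With this definition $(g\circ h)^*=h^*g^*$. The usual pull-back on $X$, which appears in the theorems, is the trace of this one.

We make the same identifications for the classes $\{S\}$, and we write $\omega$ also for its class. We write $\xi\leq\xi'$ if $\xi'-\xi$ contains a positive closed current. This does not depend on the model and is preserved by $g^*$. Put
$$\deg\xi=\xi\cdot\omega^{k-1},\qquad\|\xi\|=\inf\{\epsilon\geq0:\ -\epsilon\omega\leq\xi\leq\epsilon\omega\}.$$
The infimum is attained, since the pseudo-effective cone of a model is closed. If $S\geq0$, then $\deg\{S\}$ is the mass of $S_X$. From the definitions,
\begin{equation}\label{degnorm}
|\deg g^*\xi|\leq\|\xi\|\deg g .
\end{equation}

We use three known results. Here $\xi$ and $\xi'$ are nef classes on a model.
\begin{itemize}
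\item[(A)] If $\xi^k>k\,\xi^{k-1}\cdot\xi'$, then $\xi\geq\xi'$. This is Siu's inequality, proved for K\"ahler manifolds in \cite{Po}.
\item[(B)] The sequence $j\mapsto\xi^j\cdot\xi'^{\,k-j}$ is log-concave (Khovanskii--Teissier--Gromov).
\item[(C)] For a semi-positive model form $\alpha$ we have
$\{g^*\alpha\}^q\cdot\omega^{k-q}\leq C_X\deg_q(g)\,\{\alpha\}^q\cdot\omega^{k-q}$, where $C_X$ depends only on $(X,\omega)$ (see \cite{DS1}). In particular $\deg_q(h\circ g)\leq C_X\deg_qh\,\deg_qg$. On $\Pp^k$ the last inequality holds with $C_X=1$ (see \cite{RS}).
\end{itemize}

\begin{lemma}\label{bounds}
If $\xi$ is nef and $\deg\xi=1$, then $\xi\leq k\omega$ and
$$(k\deg g)^{1-k}\leq\deg g^*\xi\leq k\deg g .$$
In particular $\|g^*\zeta\|\leq k\deg g\,\|\zeta\|$ for every class $\zeta$.
\end{lemma}

\begin{proof}
By (A), $\xi\leq t\omega$ for every $t>k$. This gives the first assertion, the upper bound, and $g^*\omega\leq k\deg(g)\,\omega$. The last assertion follows. A pseudo-effective class has non-negative intersection with $k-1$ nef classes, so
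$$1\leq\deg_kg=g^*\xi\cdot(g^*\omega)^{k-1}\leq(k\deg g)^{k-1}\deg g^*\xi .\qedhere$$
\end{proof}

The factor $k$ in (A) causes no loss for classes whose square is small.

\begin{proposition}\label{close}
Let $\xi,\xi'$ be nef classes of degree one, and let $s\geq0$ be defined by $s^2=(\xi+\xi')^2\cdot\omega^{k-2}$. Then $\|\xi-\xi'\|\leq(k2^{k-1})^{1/2}s$.
\end{proposition}

\begin{proof}
By (B), $(\xi+\xi')^j\cdot\omega^{k-j}\leq s^j$ for $j\geq2$. Take $\eta>(k2^{k-1})^{1/2}s$. Expanding, we find
$$(\xi+\eta\omega)^k\geq\eta^k+k\eta^{k-1},\qquad(\xi+\eta\omega)^{k-1}\cdot\x'_{}\leq\eta^{k-1}+2^{k-1}s^2\eta^{k-2},$$
where $\x'_{}$ stands for $\xi'$. So (A) gives $\xi'\leq\xi+\eta\omega$. The two classes play symmetric roles.
\end{proof}

\subsection{Potentials}

A difference $S$ of positive closed $(1,1)$-currents on $X$ is written uniquely as
$$S=h(S)+dd^cu(S),\qquad h(S)\ \text{harmonic},\quad\int u(S)=0 .$$
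The maps $h$ and $u$ are linear. If $S\geq0$ has mass one, then $\|h(S)\|_\infty$, $\sup u(S)$ and $\int e^{-c_0u(S)}$ are bounded independently of $S$, for some $c_0>0$ (see \cite{GZ}). Writing $\{S\}=(\{S\}+\epsilon\omega)-\epsilon\omega$, we deduce for model currents that
\begin{equation}\label{harm}
\|h(S_X)\|_\infty\leq C\|\{S\}\| .
\end{equation}

Define $J_g$ by $g^*\omega^k=J_g\,\omega^k$. On a model where $g$ is holomorphic, $\log J_g$ is the logarithm of the squared norm of the Jacobian of the lift of $g$, minus the same function for $\pi$. So $\log J_g$ is integrable, and it is bounded below by a quasi-plurisubharmonic (qpsh) function on that model.

\begin{lemma}\label{jensen}
If $\chi$ is bounded above and $e^{-\chi}$ is integrable, then
$$-\int\chi\circ g\leq\log\deg_kg+\log\int e^{-\chi}-\int\log J_g .$$
\end{lemma}

\begin{proof}
Apply Jensen's inequality to the identity $\int e^{-\chi\circ g}J_g=\deg_k(g)\int e^{-\chi}$.
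\end{proof}

Let $K(g)$ be the supremum of $\|u(S)\circ g\|_{L^1}$ over the positive closed currents $S$ of mass one on $X$.

\begin{corollary}\label{K}
We have $K(g)<\infty$. For $f\in\Pp^N\setminus\mathcal D$ we have $K(f)\leq C(1+|\log\dist(f,\mathcal D)|)$, where $C$ depends only on $k$ and $d$.
\end{corollary}

\begin{proof}
The first assertion is Lemma \ref{jensen} with $\chi=c_0u(S)$. For the second, represent $f$ by a tuple $P$ of norm one. For $\|z\|=1$,
$$J_f=d^{-2}|\Jac P(z)|^2\,\|P(z)\|^{-2k-2}\geq c\,|\Jac P(z)|^2 .$$
The mean of $\log|\Jac P|$ on the sphere is at least $\log\|\Jac P\|-C$. By \L ojasiewicz's inequality, $\|\Jac P\|\geq c\dist(f,\mathcal D)^r$ for some $r>0$. Finally $\deg_kf\leq d^k$.
\end{proof}

Now let $(f_n)$ be any sequence of maps. For $0\leq j\leq n$ put
$$F_{j,n}=f_{n-1}\circ\dots\circ f_j,\qquad D_{j,n}=\deg F_{j,n},\qquad F_n=F_{0,n},\qquad D_n=D_{0,n},$$
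with $F_{n,n}=\mathrm{id}$. For a model current $S$, let $S_j$ be the trace of $F_{j,n}^*S$. We normalize the potential of $S_0$ as follows:
$$U_n(S)=u(S_0)+\sum_{j=1}^n\int u(S_j)\circ f_{j-1} .$$
Thus $U_n$ is linear, takes values in $L^1(X)$, and $S_0=h(S_0)+dd^cU_n(S)$. Put also
$$\Sigma_n=K(\mathrm{id})D_n+\sum_{j=1}^nK(f_{j-1})D_{j,n}.$$

\begin{lemma}\label{U}
\begin{itemize}
\item[(a)] If $\psi$ is qpsh on a model, then $U_n(dd^c\psi)=\psi\circ F_n-\int\psi$.
\item[(b)] If $S\geq0$ and $\{S\}\leq t\omega$, then $\|U_n(S)\|_{L^1}\leq t\Sigma_n$.
\item[(c)] For $p\geq n$, the difference $U_p(\omega)-U_n(F_{n,p}^*\omega)$ is a constant of modulus at most $\sum_{n<j\leq p}K(f_{j-1})D_{j,p}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $\psi_j=\psi\circ F_{j,n}$. Then $u(S_j)=\psi_j-\int\psi_j$, so $\int u(S_j)\circ f_{j-1}=\int\psi_{j-1}-\int\psi_j$. The sum telescopes.

(b) The current $S_j$ is positive, of mass at most $tD_{j,n}$.

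(c) Since $F_{j,p}^*=F_{j,n}^*F_{n,p}^*$, the terms of index $j\leq n$ are the same in both sums. The other terms are bounded as in (b).
\end{proof}

For a semi-positive model form $\alpha$, let $\Gamma(\alpha)$ be the supremum of $-\int\psi$ over all $\psi\in L^1(X)$ with essential supremum zero and $\alpha_X+\omega+dd^c\psi\geq0$. Take a model where $\alpha$ is smooth. These functions are bounded above, so they extend across the exceptional set to $(\alpha+\omega)$-psh functions with supremum zero. Such functions form a compact family, hence $\Gamma(\alpha)<\infty$.

The next estimate replaces monotonicity. What matters is that it is uniform in $\beta$, whatever the model on which $\beta$ lives.

\begin{proposition}\label{compare}
Let $\alpha$ be a semi-positive model form and $\beta$ a positive model current, with $\|\{\alpha\}-\{\beta\}\|\leq\epsilon\leq1$. Then for every $n$,
$$\int\big(U_n(\beta)-U_n(\alpha)\big)^+\leq3\epsilon\Sigma_n+\Gamma(\alpha).$$
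\end{proposition}

\begin{proof}
The class $\{\alpha\}-\{\beta\}+\epsilon\omega$ contains a positive model current $R$, and $\{R\}\leq2\epsilon\omega$. On a common model, the $dd^c$-lemma gives a qpsh function $\psi$ with
$$\beta+R=\alpha+\epsilon\omega+dd^c\psi,\qquad\sup\psi=0 .$$
Taking traces shows that $-\int\psi\leq\Gamma(\alpha)$. By Lemma \ref{U}(a),
$$U_n(\beta)-U_n(\alpha)=\epsilon U_n(\omega)-U_n(R)+\psi\circ F_n-\int\psi .$$
We have $\psi\circ F_n\leq0$. By Lemma \ref{U}(b), the first two terms on the right have $L^1$ norms at most $\epsilon\Sigma_n$ and $2\epsilon\Sigma_n$.
\end{proof}

\section{Construction of the random Green current}

In this section we prove Theorem \ref{random}. We treat at the same time the constant sequence $f_n=f$ of Theorem \ref{single}.

Extend the sequence to negative times. Let $Y$ be the resulting probability space of sequences $y=(f_n)_{n\in\mathbb Z}$, completed, and let $\sigma$ be the shift, which is ergodic. For a constant sequence, $Y$ is a point. In both cases the numbers $\deg_qf_n$ are bounded, and almost surely
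\begin{equation}\label{Kslow}
K(f_n)\leq e^{o(n)} .
\end{equation}
This follows from Corollary \ref{K} and the Borel--Cantelli lemma. By (B) we have $\lambda_2\geq1$, so $\lambda_1>1$.

\subsection{Growth of the degrees}

Put $\xi_m(y)=\{F_m^*\omega\}/D_m$. This is a nef class of degree one.

\begin{proposition}\label{degrees}
There are a constant $c>0$ and finite measurable functions $M>0$, $E\geq0$, $a>0$ on $Y$ with the following properties. Almost surely, with $A_j=\prod_{0\leq i<j}a(\sigma^iy)$:
\begin{itemize}
\item[(a)] $\|\xi_l(y)-\xi_m(y)\|\leq M(y)e^{-cm}$ for all $l\geq m$;
\item[(b)] $D_p/D_{j,p}\to A_j$ as $p\to\infty$, and $|\log(D_p/D_{j,p})-\log A_j|\leq E(\sigma^jy)$ for all $p\geq j$;
\item[(c)] $E(\sigma^jy)=o(j)$ and $A_j=\lambda_1^{j+o(j)}$ as $j\to+\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $0<c<\log\lambda_1-\frac12\log\lambda_2$ and put
$$M_0(y)=\sup_{m\geq0}\frac{e^{cm}\sqrt{\deg_2F_m}}{\min(D_m,D_{m+1})} .$$
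Then $1\leq M_0<\infty$ almost surely. The class $\xi_m+\xi_{m+1}$ is the pull-back by $F_m$ of $\omega/D_m+f_m^*\omega/D_{m+1}$. Since the degrees of $f_m$ are bounded, (C) and Proposition \ref{close} give
$$\|\xi_{m+1}-\xi_m\|\leq CM_0e^{-cm}.$$
This proves (a), with $M$ a constant multiple of $M_0$.

By Lemma \ref{bounds} there is a constant $b$ such that $b^{-1}\leq\deg f_i^*\xi\leq b$ for every $i$ and every nef class $\xi$ of degree one. In particular $D_m\geq D_{1,m}/b$. By (C), $\deg_2F_m\leq C\deg_2F_{1,m}$. Hence $M(y)\leq CM(\sigma y)$.

We may therefore apply Birkhoff's theorem to $\log M-\log M\circ\sigma$, which is bounded above. It shows that $\frac1n\log M(\sigma^ny)$ has almost sure limits as $n\to\pm\infty$. These limits are zero, because this quantity tends to zero in probability. So
\begin{equation}\label{tempered}
\log M(\sigma^ny)=o(|n|).
\end{equation}

By (a) and \eqref{degnorm}, the numbers $\deg f_0^*\xi_m(\sigma y)$ converge to a limit $a(y)\in[b^{-1},b]$. For $1\leq i\leq p$ we have $D_{i-1,p}/D_{i,p}=\deg f_{i-1}^*\xi_{p-i}(\sigma^iy)$, and thus
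\begin{equation}\label{ratio}
\Big|\log\frac{D_{i-1,p}}{D_{i,p}}-\log a(\sigma^{i-1}y)\Big|\leq C\min\big(1,M(\sigma^iy)e^{-c(p-i)}\big).
\end{equation}
Sum over $1\leq i\leq j$ and use $p-i\geq j-i$. We obtain (b) with
$$E(y)=C\sum_{l\geq0}\min\big(1,M(\sigma^{-l}y)e^{-cl}\big).$$
For $0<\eta<c/2$, \eqref{tempered} gives $M(\sigma^iy)\leq C_\eta(y)e^{\eta|i|}$. So for $j\geq0$,
$$E(\sigma^jy)\leq C\sum_{l\geq0}\min\big(1,C_\eta(y)e^{\eta j-cl/2}\big)\leq C'_\eta(y)+2C\eta j/c .$$
Hence $E$ is finite and $E(\sigma^jy)=o(j)$. Finally, (b) with $p=j$ gives $A_j=D_je^{o(j)}$.
\end{proof}

For a constant sequence we get $a=\lambda_1$. Summing \eqref{ratio} for $i=1$ over $p$ then shows that $D_n/\lambda_1^n$ has a positive finite limit.

\subsection{Construction of the Green current}

Put $u_p=U_p(\omega)/D_p$. The trace of $F_p^*\omega/D_p$ is $h_p+dd^cu_p$, where the harmonic forms $h_p$ converge by \eqref{harm} and Proposition \ref{degrees}(a). So we have to study $u_p$.

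By \eqref{Kslow} and Proposition \ref{degrees}(b),(c), the numbers
$$t_n=\sum_{j>n}K(f_{j-1})\sup_{p\geq j}\frac{D_{j,p}}{D_p}$$
are finite and tend to zero, almost surely. With $B=K(\mathrm{id})+t_0$, we have $\Sigma_p\leq BD_p$, hence $\|u_p\|_{L^1}\leq B$. We measure the failure of monotonicity by
$$\rho_p=\sup_{p'\geq p}\int(u_{p'}-u_p)^+\leq2B .$$

\begin{lemma}\label{rho}
The sequence $\rho_p$ tends to zero in probability, and almost surely along a set $\mathcal N$ of density one. For a constant sequence it tends to zero.
\end{lemma}

Let us first deduce the convergence from this lemma. For $p'\geq p$ we have $\int u_{p'}\leq\int u_p+\rho_p$. So the bounded sequence $\int u_p$ converges along $\mathcal N$. Moreover
$$\|u_{p'}-u_p\|_{L^1}\leq2\rho_p+\Big|\int u_{p'}-\int u_p\Big| .$$
Hence $u_p$ converges in $L^1$ along $\mathcal N$ to a function $G$. We define the \emph{Green current} by
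$$T(y)=\lim h_p+dd^cG .$$
It is the limit of $F_p^*\omega/D_p$ along $\mathcal N$, so it is positive, closed and of mass one. It is also the limit of the Ces\`aro means, so it depends measurably on $y$.

For every $p$ we have $\int(G-u_p)^+\leq\rho_p$. For $q\in\mathcal N$ and $p\geq q$ we have $\int(u_p-G)^+\leq\rho_q+\|u_q-G\|_{L^1}$. Thus $\|u_p-G\|_{L^1}\leq\rho_p+o(1)$ almost surely. This gives convergence in probability, and convergence along all integers for a constant sequence.

On $\Pp^k$, a hyperplane satisfies $[H]=\omega+dd^c\phi_H$, where $\phi_H\leq0$ and the average of $\phi_H(x)$ over $H$ is a finite constant independent of $x$. Since $\sum1/D_n<\infty$, Fubini's theorem gives $\sum\|\phi_H\circ F_n\|_{L^1}/D_n<\infty$ for almost every $H$. This is the argument of \cite{RS}, and it gives the last assertion of Theorem \ref{random}.

\medskip
\noindent{\bf Proof of Lemma \ref{rho}.}
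Write $\alpha_l(y)=F_l^*\omega/D_l$, a semi-positive model form of class $\xi_l(y)$. Put
$$\delta_m(y)=M(y)e^{E(y)-cm},\qquad\Gamma_m(y)=\Gamma(\alpha_m(y)).$$
The function $\Gamma_m$ is finite. It is measurable, because $\{\Gamma_m>t\}$ is the projection of a Borel subset of $Y\times L^1(X)$.

Fix $n$ and $m$. Put $z=\sigma^ny$, $\epsilon=M(z)e^{-cm}$ and $\delta=\delta_m(z)$, and suppose that $\delta\leq1$. Then $\epsilon\leq1$. Proposition \ref{degrees}(b) with $p=j=n$ gives
\begin{equation}\label{angle}
\epsilon D_n\leq\delta A_n .
\end{equation}
The numbers $r_l=\deg F_n^*\xi_l(z)=D_{n+l}/D_{n,n+l}$ tend to $A_n$ as $l\to\infty$. By Proposition \ref{degrees}(a), \eqref{degnorm} and \eqref{angle}, we have $|r_l-A_n|\leq\delta A_n$ for $l\geq m$. By Lemma \ref{U}(c), the function $U_n(\alpha_l(z))/r_l$ differs from $u_{n+l}$ by a constant of modulus at most $t_n$. Therefore
$$\big\|A_n^{-1}U_n(\alpha_l(z))-u_{n+l}\big\|_{L^1}\leq\delta B+2t_n\qquad(l\geq m).$$

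Now apply Proposition \ref{compare} to $\alpha=\alpha_m(z)$ and $\beta=\alpha_l(z)$. Using $\Sigma_n\leq BD_n$ and \eqref{angle}, we get
$$A_n^{-1}\int\big(U_n(\alpha_l(z))-U_n(\alpha_m(z))\big)^+\leq3\delta B+\Gamma_m(z)/A_n .$$
These bounds do not depend on $l\geq m$. Hence
\begin{equation}\label{main}
\rho_{n+m}\leq5B\,\delta_m(\sigma^ny)+4t_n+\Gamma_m(\sigma^ny)/A_n .
\end{equation}

Let $0<\eta<1$. Choose $m$, and then $L$, so that the set $Y_\eta=\{\delta_m\leq\eta,\ \Gamma_m\leq L\}$ has probability greater than $1-\eta$. Since $t_n\to0$ and $A_n\to\infty$, \eqref{main} gives $\rho_{n+m}\leq5B\eta+o(1)$ for the integers $n$ with $\sigma^ny\in Y_\eta$.

For each $n$ this event has probability greater than $1-\eta$, which proves convergence in probability. By Birkhoff's theorem, it almost surely occurs for a set of $n$ of density greater than $1-\eta$. Letting $\eta\to0$ along a sequence, we see that the Ces\`aro means of the bounded non-negative sequence $\rho_p$ tend to zero. So $\rho_p$ tends to zero along a set of density one. If $Y$ is a point, then $Y_\eta=Y$ and $\rho_p\to0$. \qed

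\subsection{Invariance properties and an example}

\begin{proposition}\label{invariance}
Almost surely, $f_0^*T(\sigma y)=a(y)T(y)$ on the open set where $f_0$ is a local biholomorphism.
\end{proposition}

\begin{proof}
On this open set the traces satisfy
$$f_0^*\Big(\frac{F_{1,p}^*\omega}{D_{1,p}}\Big)=\frac{D_p}{D_{1,p}}\cdot\frac{F_p^*\omega}{D_p}.$$
Let $p$ tend to infinity in a set of density one along which both sequences of currents converge.
\end{proof}

The exceptional times in Theorem \ref{random} cannot be avoided. On $\Pp^2$, take
$$f_n(x,w)=(x^2,\ w+s_nx^4),$$
where the $s_n\in(0,1]$ are independent and identically distributed, and $\log^+\log(1/s_0)$ is not integrable. These maps stay in a compact subset of $\Pp^N\setminus\mathcal D$, with $d=4$. We have
$$F_n(x,w)=\Big(x^{2^n},\ w+\sum_{j<n}s_jx^{2^{j+2}}\Big),$$
so $D_n=2^{n+1}$ for $n\geq1$, and $\lambda_1=\lambda_2=2$. Consider the potentials $D_n^{-1}\log\|(1,F_n)\|$ on $\Cc^2$. They tend to $\log^+|x|$ along the times where $s_{n-1}$ stays above a fixed positive constant. They tend to $\frac12\log^+|x|$ along the times where $s_{n-1}\leq e^{-3^n}$. By the Borel--Cantelli lemma, there are almost surely infinitely many times of each kind.

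\section{Convergence theorems for a single map}

In this section $f_n=f$ for all $n$, and $\lambda=\lambda_1$. By (C), $D_n\geq\lambda^n/C_X$. In both theorems $\lambda>1$ and $D_n=O(\lambda^n)$, so $\Sigma_n=O(\lambda^n)$.

\subsection{Pull-backs of other currents}

We finish the proof of Theorem \ref{single}. By the previous section, $\lambda^{-n}(f^n)^*\omega$ converges to a non-zero current $T$ with the stated invariance.

Let $\omega'$ be another K\"ahler form, and put $D'_m=\deg\{(f^m)^*\omega'\}$, which is comparable to $D_m$. Consider $\alpha=(f^m)^*\omega/D_m$ and $\alpha'=(f^m)^*\omega'/D'_m$. By (C) and Proposition \ref{close},
$$\|\{\alpha\}-\{\alpha'\}\|\leq\epsilon_m:=C\sqrt{\deg_2f^m}/D_m\longrightarrow0 .$$
For $m$ large, we apply Proposition \ref{compare} in both directions and obtain
$$\limsup_{n\to\infty}\lambda^{-n}\|U_n(\alpha)-U_n(\alpha')\|_{L^1}\leq C\epsilon_m .$$
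By Lemma \ref{bounds} and \eqref{harm}, the harmonic part of the trace of $\lambda^{-n}(f^n)^*(\alpha-\alpha')$ is also $O(\epsilon_m)$. So every limit value $T'$ of $\lambda^{-n}(f^n)^*\omega'$ satisfies
$$|\langle T'-(D'_m/D_m)T,\varphi\rangle|\leq C\epsilon_m\|\varphi\|_{C^2}$$
for all test forms $\varphi$. As $m$ is arbitrary, there is only one limit value, and it is a multiple of $T$.

Every smooth closed real $(1,1)$-form is a difference of K\"ahler forms, so the same conclusion holds for it. The coefficient of $T$ is computed by pairing with $\omega^{k-1}$. It therefore depends only on the class, and linearly. This defines $\ell$.

Now let $S=\alpha+dd^c\chi$ be positive with zero Lelong numbers, where $\alpha$ is smooth and $\chi\leq0$. We must show that $\lambda^{-n}\chi\circ f^n\to0$ in $L^1$.

Take a qpsh function $\psi\leq\log J_f$ on a model. The current $dd^c\psi$ is a difference of two positive model currents. Their classes are at most $C\omega$, since $\omega$ is big on every model. By Lemma \ref{U}(a),(b), $\|\psi\circ f^j\|_{L^1}=O(\lambda^j)$. The chain rule then gives
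$$-\int\log J_{f^n}\leq-\sum_{j<n}\int\psi\circ f^j\leq C\lambda^n .$$
By Skoda's theorem, $e^{-t\chi}$ is integrable for every $t>0$. Lemma \ref{jensen} applied to $t\chi$ yields $\limsup\lambda^{-n}\|\chi\circ f^n\|_{L^1}\leq C/t$, with $C$ independent of $t$. This proves Theorem \ref{single}. \qed

\subsection{Convergence in mean}

We prove Theorem \ref{mean}. We use projective models, and all the classes below are real divisor classes. Put
$$\alpha_m=\frac1m\sum_{j<m}\lambda^{-j}(f^j)^*\omega,\qquad x_m=\{\alpha_m\}.$$

\begin{lemma}\label{ergodic}
The sequence $(x_m)$ is Cauchy for $\|\cdot\|$.
\end{lemma}

\begin{proof}
We first find a Cauchy sequence of convex combinations, by maximizing the volume. We use Diskant's inequality \cite[Theorem F]{BFJ2}: if $P,Q$ are big and nef, and $s$ is the largest number with $P\geq sQ$, then
$$(P^{k-1}\cdot Q)^{\frac k{k-1}}-P^k\,(Q^k)^{\frac1{k-1}}\geq\Big((P^{k-1}\cdot Q)^{\frac1{k-1}}-s\,(Q^k)^{\frac1{k-1}}\Big)^k .$$

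Let $\mathcal C_i$ be the convex hull of $\{x_m:m\geq i\}$. Its elements are nef, and they are at most $C\omega$ by Lemma \ref{bounds}. So the numbers $V_i=\sup_{\zeta\in\mathcal C_i}(\zeta+\omega)^k$ are finite, and they decrease to a limit $V\geq1$. Choose $\zeta_i\in\mathcal C_i$ with $(\zeta_i+\omega)^k\to V$.

For $l\geq i$ put $P=\zeta_i+\omega$ and $Q=\zeta_l+\omega$, and let $i\to\infty$. By (B), each number $P^j\cdot Q^{k-j}$ is at least $V-o(1)$. Their binomial average is $((P+Q)/2)^k\leq V_i$. So all of them equal $V+o(1)$, uniformly in $l$. Diskant's inequality then gives $P\geq(1-o(1))Q$ and $Q\geq(1-o(1))P$. Hence $(\zeta_i)$ is Cauchy.

We conclude as in the mean ergodic theorem. The powers of $\mathcal A=\lambda^{-1}f^*$ are uniformly bounded for $\|\cdot\|$, by Lemma \ref{bounds}. Let $\mathcal A_m=\frac1m\sum_{j<m}\mathcal A^j$, so that $x_m=\mathcal A_m\omega$. Write
$$x_m-\zeta_i=\mathcal A_m(\omega-\zeta_i)+\mathcal A_m(\zeta_i-\zeta_l)+(\mathcal A_m\zeta_l-\zeta_l)+(\zeta_l-\zeta_i).$$
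The third term tends to zero as $l\to\infty$, because $\|\mathcal A\zeta_l-\zeta_l\|\leq C/l$. The first tends to zero as $m\to\infty$, because $\zeta_i$ is a convex combination of classes $\mathcal A^j\omega$. Therefore $\limsup_m\|x_m-\zeta_i\|\leq C\sup_{l\geq i}\|\zeta_l-\zeta_i\|$, which tends to zero as $i\to\infty$.
\end{proof}

Put $\epsilon_m=\sup_{l\geq m}\|x_l-x_m\|$, $v_n=\lambda^{-n}U_n(\omega)$ and $v_{n,m}=\frac1m\sum_{j<m}v_{n+j}$. The trace of $\alpha_m$ has potential $v_{0,m}$, and its harmonic part converges by \eqref{harm}. The functions $v_n$ are $C\omega$-psh and bounded in $L^1$. So the sequence $(v_{0,m})$ is relatively compact in $L^1$. Let $v$ and $v'$ be two of its limit values.

By Lemma \ref{U}(c), $\lambda^{-n}U_n(\alpha_m)=v_{n,m}+O(\lambda^{-n})$, uniformly in $m$. For $m$ large and $l\geq m$, Proposition \ref{compare} therefore gives
$$\int(v_{n,l}-v_{n,m})^+\leq C\epsilon_m+(C+\Gamma(\alpha_m))\lambda^{-n}.$$
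For fixed $n$, $v_{n,l}-v_{0,l}\to0$ in $L^1$ as $l\to\infty$. So the inequality holds with $v$ in place of $v_{n,l}$. Now average it over $n<l$. For fixed $m$, the difference $\frac1l\sum_{n<l}v_{n,m}-v_{0,l}$ also tends to zero in $L^1$. Along a suitable subsequence of integers $l$ we get
$$\int(v-v')^+\leq C\epsilon_m .$$
Thus $v\leq v'$, and $v=v'$ by symmetry.

So the traces of $\alpha_m$ converge to a current $T$, of mass at least $1/C_X$. The trace of $\lambda^{-1}f^*\alpha_m-\alpha_m$ has mass $O(1/m)$, which gives the invariance as in Proposition \ref{invariance}. \qed

\section{Currents of higher bidegree}

In this section we prove Theorem \ref{higher}. We join two plane maps, each extremely close to maps that are not algebraically stable. Such maps are produced by an invariant line carrying a rotation, a known device (see \cite{Fa1}).

\subsection{A family of plane maps}

For $|\tau|=1$, let $f_\tau$ be the quadratic birational map of $\Pp^2$ given by
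$$P_\tau(x,y,z)=\big(\tau x(x-z)+y(x+z),\ 2y(x+z),\ z(x-z)\big).$$
Its indeterminacy points are $[1:0:1]$ and $[0:1:0]$. Its Jacobian is a constant multiple of $(x+z)(x-z)^2$, so the only curves that can be contracted are the lines $x=\pm z$.

The line $x=z$ is sent to $[1:2:0]$. On the invariant line $z=0$, the map acts on $w=x/y$ by $w\mapsto(\tau w+1)/2$. This preserves $\{0<|w|<1\}$, so the orbit of $[1:2:0]$ avoids the indeterminacy points.

The line $x=-z$ is sent to $[-\tau:0:1]$. On the invariant line $y=0$, the map acts by $x/z\mapsto\tau x/z$. So the orbit of this point meets an indeterminacy point exactly when $\tau$ belongs to
$$\mathcal R=\{\tau:\ \tau^j=-1\text{ for some }j\geq1\},$$
which is countable and dense in the circle.

The components of an iterate $P_\tau^n$ acquire a common factor exactly when a curve is sent into the indeterminacy set (see \cite{Si}). Hence, for $\tau\notin\mathcal R$, the set $\{P_\tau^n=0\}\subset\Cc^3$ is a non-empty finite union of lines for every $n\geq1$. For $\tau\in\mathcal R$, it contains a surface for all large $n$.

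\subsection{Divergence of the pull-backs}

On $\Pp^5$, with coordinates $[u:u']$ where $u,u'\in\Cc^3$, put
$$g_{\tau,\tau'}[u:u']=[P_\tau(u):P_{\tau'}(u')] .$$
Let $Q_n=(P_\tau^n,P_{\tau'}^n)$ and $Z_n=\{Q_n=0\}\subset\Pp^5$. The sets $Z_n$ increase with $n$. The condition $\dim Z_n\leq2$ is open in $(\tau,\tau')$, and it holds if at most one of the two parameters is in $\mathcal R$.

Under this condition, three generic linear combinations of the components of $Q_n$ intersect properly, along a two-dimensional cycle of degree $8^n$. Let $\Theta_n$ be the unitary average of these cycles, divided by $8^n$. Proper intersections vary continuously. By dominated convergence, $\Theta_n$ is therefore continuous in $(\tau,\tau')$ on $\{\dim Z_n\leq2\}$. Separating the part of the cycles contained in $Z_n$, we have
\begin{equation}\label{king}
8^n\Theta_n=(g_{\tau,\tau'}^n)^*\omega^3+\sum_Wm_W[W],
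\end{equation}
where $W$ runs over the two-dimensional components of $Z_n$, and $m_W\geq1$.

Put $r=\log(\|u\|/\|u'\|)$, and let $\omega_u$ be the pull-back of the Fubini--Study form of $\Pp^2$ by $[u:u']\mapsto[u]$. Consider the smooth test form
$$\varphi=\chi(r)\,dr\wedge d^cr\wedge\omega_u .$$
Here $\chi$ has compact support, and is normalized so that $\chi(r)\,dr\wedge d^cr$ has integral one on each line joining the planes $\{u'=0\}$ and $\{u=0\}$.

\begin{lemma}\label{two}
If $\tau\in\mathcal R$ and $\tau'\notin\mathcal R$, then $\langle\Theta_n,\varphi\rangle\to1$. If $\tau\notin\mathcal R$ and $\tau'\in\mathcal R$, then $\langle\Theta_n,\varphi\rangle\to0$.
\end{lemma}

\begin{proof}
In both cases $Z_n$ has a two-dimensional component for some $n$. For this $n$, \eqref{king} gives $\deg_3g_{\tau,\tau'}^n<8^n$. By submultiplicativity, $\deg_3g_{\tau,\tau'}^n=o(8^n)$ as $n\to\infty$. So $\Theta_n$ has mass $1-o(1)$ on the surfaces $W$.

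In the first case, each $W$ is a cone over a curve of $\{u'=0\}$, with vertex in $\{u=0\}$. Integrating first along the lines of the cone gives $\int_W\varphi=\deg W$. In the second case, each $W$ is a cone over a curve of $\{u=0\}$, with vertex in $\{u'=0\}$. Then $[u]$ is constant on $W$, so $\int_W\varphi=0$.
\end{proof}

Put $\mu_n=\frac1n\sum_{j=1}^n\langle\Theta_j,\varphi\rangle$, a continuous function on $\{\dim Z_n\leq2\}$. For each $n_0$, the parameters with $\mu_n>2/3$ for some $n\geq n_0$ form an open subset of the torus. This subset is dense by Lemma \ref{two}. The same holds for the condition $\mu_n<1/3$. By Baire's theorem, there are $\tau,\tau'\notin\mathcal R$ such that
$$\liminf\mu_n\leq\tfrac13,\qquad\limsup\mu_n\geq\tfrac23 .$$

Let $g=g_{\tau,\tau'}$ for such a pair. Then $\dim Z_n=1$ for every $n\geq1$. So $\deg_qg^n=2^{qn}$ for $q\leq3$, and $\Theta_n=8^{-n}(g^n)^*\omega^3$. The Ces\`aro means of this sequence diverge, hence so does the sequence.

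Finally, $g$ is semi-conjugate to $f_\tau\times f_{\tau'}$, whose dynamical degrees are $1,2,4,2,1$. The fibers are lines, and $g$ acts between them with degree two. By the product formula of \cite{DN}, the dynamical degrees of $g$ are $1,2,4,8,4,2$. This proves Theorem \ref{higher}. \qed

\end{document}
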